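\documentclass[11pt, leqno]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[all]{xy}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathfrak{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Rg}{\mathbb{R}\Gamma}
\newcommand{\RG}{\mathbb{R}\underline{\Gamma}^\dag}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dR}{{\rm dR}}

\title{$p$-Adic Nearby Cycles and Weight Spectral Sequences in Mixed Characteristic via Arithmetic $\D$-modules}
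\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Let $\V$ be the ring of integers of a $p$-adic field. For a smooth $\V$-scheme, we show that extension of scalars from the algebraic differential operators of the generic fiber to Berthelot's sheaf $\D^\dag$ is a nearby cycle functor. It is exact and commutes with duality and proper pushforward. It sends every $\D$-module of geometric origin, however bad its reduction, to an overholonomic module whose constituents have Frobenius structures. For any projective model of a smooth variety, we construct on the image of the structure sheaf a canonical Frobenius and a canonical monodromy operator, which induce those of Hyodo--Kato on cohomology. This gives a $p$-adic weight spectral sequence for every projective model.
\end{abstract}

\section{Introduction}
The weight spectral sequences of Steenbrink \cite{St} and Rapoport--Zink \cite{RZ} compute the cohomology of the generic fiber of a degeneration from its closed fiber. Behind both lies the nearby cycle functor. It is defined for all models and all coefficients, is exact for the perverse t-structure, and commutes with duality and proper pushforward. T.~Saito \cite{Sa} used these properties to make the $l$-adic spectral sequence functorial.

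In $p$-adic cohomology, Hyodo and Kato \cite{HK} put a Frobenius $\varphi$ and a monodromy operator $N$ on the de Rham cohomology of a variety with semi-stable reduction. The weight spectral sequence is due to Mokrane \cite{Mo} and Nakkajima \cite{Na}, and there are motivic constructions at the level of cohomology \cite{BGV}, \cite{Cao}. Less is available at the level of sheaves. Tsuji \cite{Ts2} constructed nearby cycles of log schemes with $\D$-modules that are not those of Berthelot. Within Berthelot's theory, Abe and Caro \cite{AC2} defined unipotent nearby cycles along a function in characteristic $p$. Liu \cite{Liu} carried their definition over to $k[[t]]$ and derived the weight spectral sequence of a strictly semi-stable scheme from it. These two constructions differentiate with respect to the parameter $t$, and so do not apply to a family over a ring of mixed characteristic.

We show that in mixed characteristic the functor is given by a simple formula. Let $K/\Q_p$ be a finite extension with valuation ring $\V$, and let $P$ be a smooth quasi-projective $\V$-scheme with completion $\P$. For a coherent algebraic $\D$-module $M$ on $P_K$, put
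$$\Psi(M) := \D^\dag_{\P,\Q}\otimes_{\D_{P_K}} M .$$
We call a holonomic $M$ \emph{of geometric origin} if each simple constituent of $M$ is a direct summand of $\H^i g_+\O_Y$ for some smooth $K$-variety $Y$ and some projective morphism $g:Y\to P_K$. Our first main theorem is the following.
\medskip

\noindent{\bf Theorem \ref{main-coeff}.} {\it The functor $\Psi$ is exact and commutes with duality, proper pushforward and smooth pullback. If $M$ is of geometric origin, then $\Psi(M)$ is overholonomic of finite length, and each of its simple constituents admits a Frobenius structure for some power of Frobenius.}
\medskip

Nothing is assumed on the reduction of the support or of the singularities of $M$. Some condition on $M$ is needed, since the module defined by $t\partial_t-\lambda$ with $\lambda\in\mathbb Z_p-\Q$ has no Frobenius structure. The costalk of $\Psi(M)$ at a point is the compactly supported de Rham cohomology of $M$ on the residue polydisc of that point (Lemma \ref{tube}), as one expects of nearby cycles.

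The key step is a Hyodo--Kato isomorphism of sheaves (Theorem \ref{hk}). Let $f=t_0\cdots t_r$ and let $\pi$ be a uniformizer. The $\D$-module $\O[1/(f-\pi)]/\O$ of the smooth hypersurface $f=\pi$ is simple. We prove that its image under $\Psi$ is the nearby cycle module of $f$ in characteristic $p$ studied in \cite{AC2} and \cite{Liu}. The isomorphism is explicit:
$$\frac{1}{f-\pi}\longmapsto \frac{(f/\pi)^x}{f-\pi},$$
where $x$ is a nilpotent variable. This is the origin of $\varphi$ and $N$ in our second main theorem.
\medskip

\noindent{\bf Theorems \ref{main-model}, \ref{main-wss} and \ref{comparison}.} {\it Let $X$ be any flat projective $\V$-scheme whose generic fiber is smooth and geometrically connected of dimension $d$, and put $\Psi_X=\Psi(\O_{X_K})$. After a finite extension of $K$, the module $\Psi_X$ carries canonical operators $\varphi$ and $N$, compatible with the trace maps of all morphisms. On $H^n_\dR(X_K)$ they induce the operators of $D_{\rm pst}$ of $p$-adic \'etale cohomology. The weight filtration gives a spectral sequence
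$$E_1^{u,v}=H^{u+v-d}\bigl(X_s,\,Gr^W_{d-u}(\Psi_X(-d))\bigr)\Rightarrow H^{u+v}_\dR(X_K),$$
which degenerates at $E_2$. If $X$ is strictly semi-stable, then}
$$E_1^{u,v}=\bigoplus_{i\geq\max(0,-u)}H^{v-2i}_{\rm rig}(D^{(u+2i)}/K)(-i).$$
Here $X_s$ is the closed fiber and $D^{(m)}$ is the disjoint union of the $(m+1)$-fold intersections of its components.

The functor $\Psi$ has been computed in special cases. These include relative normal crossings divisors \cite{Be1}, hypergeometric and other rigid connections \cite{Mi}, \cite{XY}, and, for related rings, Kummer connections on the line \cite{AW}. Bode and Wiersig \cite{BW} study Gauss--Manin connections over the completed differential operators of the rigid generic fiber. The use of the modules $f^x$ is Beilinson's \cite{Bei}, and the calculation of graded pieces in Lemma \ref{B} is an algebraic form of Liu's. The map that evaluates at $f=\pi$ is a dual, sheaf-theoretic form of the Hyodo--Kato map of Ertl and Yamada \cite{EY}.

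We do not prove the weight-monodromy conjecture. We show that the weight filtration of $\Psi_X$ is its monodromy filtration only for strictly semi-stable $X$. The conjectures of \cite{Liu} over $k[[t]]$ are not treated here.

The paper is organized as follows. Section \ref{sec-pre} lists the facts we use and constructs global embeddings of semi-stable schemes. Section \ref{sec-psi} gives the formal properties of $\Psi$, and section \ref{sec-hk} proves the Hyodo--Kato isomorphism. Section \ref{sec-ss} constructs $\varphi$ and $N$ in the semi-stable case, and section \ref{sec-gen} passes to general coefficients and models. The spectral sequence and the comparison with Hyodo--Kato cohomology are in section \ref{sec-wss}.

\subsection*{Convention}
The residue field $k$ of $\V$ has $q$ elements. The valuation and the logarithm of $\bar K$ are normalized by ${\rm ord}(p)=1$ and $\log p=0$. Finite extensions of $K$ are taken in $\bar K$. All schemes are quasi-projective, and smooth schemes are equidimensional. For a $\V$-scheme $X$, we write $X_K$ and $X_s$ for its two fibers. In both theories of $\D$-modules, $g^!$ is $\mathbb Lg^*$ shifted by the relative dimension. We write $\Rg(X_s,-)$ and $H^n(X_s,-)$ for the pushforward to a point and its cohomology.

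\section{Preliminaries}\label{sec-pre}
\subsection{Arithmetic $\D$-modules}
Let $P$ be smooth over $\V$. We regard the sheaf $\D=\D_{P_K}$ as a sheaf on $P$, and we put $\D^\dag=\D^\dag_{\P,\Q}$. The sheaf of functions with overconvergent singularities along $f=0$, with $p$ inverted, is denoted by $\O(^\dag f)$. We use the following facts.

\begin{itemize}
\item[(D1)] The sheaf $\D^\dag$ is coherent and flat over $\widehat\D^{(0)}_{\P,\Q}$ \cite[3.5, 3.6]{Be2}. For a smooth morphism, the relative Spencer complex resolves the transfer bimodule \cite[4.3]{Be3}.
\item[(D2)] (Berthelot--Kashiwara) Pushforward identifies the coherent modules on a smooth closed formal subscheme with the coherent modules supported on it \cite[5.3.3]{Be3}.
\item[(D3)] Let $t_0,t_1,\dots$ be \'etale coordinates and $f=t_0\cdots t_r$, where $f=1$ is allowed. Then $\O(^\dag f)$ is generated by $1/f$, whose annihilator is generated by $\partial_it_i$ $(i\leq r)$ and $\partial_i$ $(i>r)$ \cite[3.2.2, 4.3.2]{Be1}.
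\item[(D4)] Overholonomic complexes are stable under direct summands, extensions, cohomology, duality, $g^!$, proper $g_+$ and the local cohomology functors $\RG_S$. These functors commute with Frobenius and with finite extension of $K$. For proper $g$, the pair $(g_+,g^!)$ is adjoint, compatibly with Frobenius \cite{Ca}, \cite{Ab1}, \cite[\S1]{AC1}. Overholonomic modules with Frobenius structure have finite length, and their constituents have Frobenius structures for a power of Frobenius \cite[\S1]{AC2}. The thick subcategory ${\rm Hol}_F$ that they generate is preserved by finite restriction of scalars \cite[1.4]{Ab2}.
\item[(D5)] Mixed $F$-modules are stable under subquotients, extensions and cohomology of proper pushforward. They have a weight filtration with pure graded pieces, and proper pushforward preserves purity \cite[\S4]{AC1}.
\end{itemize}
For a smooth $k$-variety $S$ of dimension $e$, let $\O_S$ be the $F$-module such that $\O_S[e]$ is the extraordinary pullback of $K$. It is pure of weight $-e$. If $S$ is projective, then \cite[3.14]{Ab1} gives
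\begin{equation}\label{rig}
H^n(S,\O_S)\simeq H^{n+e}_{\rm rig}(S/K)(e).
\end{equation}
The twist $(e)$ multiplies $\varphi$ by $q^{-e}$.

\begin{definition}
Let $F$ be the $q$-th power Frobenius. A $(\varphi,N)$-structure on an overholonomic complex $\E$ is an isomorphism $\varphi:F^*\E\to\E$ together with a nilpotent endomorphism $N$ such that $N\varphi=q\,\varphi\, F^*(N)$. A morphism commuting with $\varphi$ and $N$ is called equivariant.
\end{definition}
When $K$ is enlarged, $\varphi$ is replaced by the corresponding power.

\subsection{Monomial embeddings}
\begin{definition}
A monomial pair $(Z,f)$ consists of a smooth $\V$-scheme $Z$, a function $f$, and a decomposition ${\rm div}(f)=\sum Z_i$ into smooth divisors, such that locally there are \'etale coordinates with $f=t_0\cdots t_r$ in which the nonempty $Z_i$ are defined by the factors of $f$.

Let $X$ be a projective strictly semi-stable $\V$-scheme, and let $D_0,\dots,D_n$ be the components of $X_s$. A monomial embedding of $X$ is a closed immersion into a monomial pair such that $f|_X$ is a uniformizer $\pi$ of $\V$ and $Z_i\cap X=D_i$.
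\end{definition}
For a set $J$ of indices, we put $Z_J=\bigcap_{i\in J}Z_i$ and $D_J=\bigcap_{i\in J}D_i$.

\begin{lemma}\label{embed}
Every such $X$ has a monomial embedding in which $Z$ is an open toric subscheme of a smooth projective split toric scheme and $f$ is a character.
\end{lemma}
\begin{proof}
For $i\geq1$, write $\O(D_i)$ as a difference of very ample line bundles. We obtain a closed immersion of $X$ into a product $Q$ of projective spaces, and line bundles $L_i$ on $Q$ that restrict to $\O(D_i)$. The inverse $L_0$ of their tensor product restricts to $\O(D_0)$, by means of $\pi$. Let $Z$ be the total space of $\bigoplus_{i\geq0}L_i$, and let $f$ be the product of the tautological sections. The canonical sections of the $\O(D_i)$ embed $X$ in $Z$. The projective closure of $Z$ over $Q$ is the required compactification.
\end{proof}

\begin{lemma}\label{lift}
Let $\V'/\V$ be a finite extension of ramification index $e$. Let $Y$ be projective and strictly semi-stable over $\V'$, and let $g:Y\to X_{\V'}$ be a morphism. Let $(Z,f)$ and $(W,h)$ be monomial embeddings of $X$ and $Y$, with $f|_X=\pi$ and $h|_Y=\pi'$. Then there are a monomial embedding $(W',h')$ of $Y$ and morphisms $W'\to W$ and $G:W'\to Z_{\V'}$, extending ${\rm id}_Y$ and $g$, such that $h'$ is the pullback of $h$ and
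\begin{equation}\label{Gf}
G^*(f/\pi)=(h'/\pi')^e .
\end{equation}
\end{lemma}
\begin{proof}
Write $g^*D_i=\sum_j m_{ij}(W_j\cap Y)$, so that $\sum_im_{ij}=e$, and put $u=\pi/\pi'^e$. Let $W'$ be the scheme over $W\times Z_{\V'}$ that classifies families of isomorphisms $\lambda_i:\O(\sum_jm_{ij}W_j)\to\O(Z_i)$ which respect the canonical sections and whose tensor product sends $h^{-e}$ to $uf^{-1}$. Then (\ref{Gf}) holds, and $Y$ embeds in $W'$.

Near a point of $Y_s$, take coordinates with $f=t_0\cdots t_r$ and $h=\prod s_j$, all factors vanishing at that point. The equations of $W'$ are $t_i=\lambda_i\prod_js_j^{m_{ij}}$ and $\prod\lambda_i=u$. So $W'$ is the base change of the smooth morphism $Z\to\A^{r+1}$ to $W\times\mathbb G_m^r$. Hence $W'\to W$ is smooth on a neighborhood of $Y_s$. This neighborhood contains $Y$ because $Y$ is proper, and we replace $W'$ by it.
\end{proof}

\section{The functor $\Psi$}\label{sec-psi}
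\subsection{Cohomological operations}
For a coherent $\D$-module $M$, restrict $\D$ and $M$ to the topological space $P_s$ and put $\Psi(M)=\D^\dag\otimes_\D M$. This is a coherent $\D^\dag$-module, supported in the closure of the support of $M$. Its formation commutes with finite extension of $K$.

\begin{proposition}\label{formal}
Let $g:P\to P'$ be a morphism of smooth $\V$-schemes.

(i) $\Psi$ is exact and $\Psi\DD\simeq\DD\Psi$.

(ii) Let $M\in D^b_{\rm coh}(\D)$. If the closure of its support is proper over $P'$, then $\Psi(g_+M)\simeq g_+\Psi(M)$.

(iii) Let $M'$ be a coherent complex on $P'_K$. Suppose that $g$ is smooth, or that $M'$ is holonomic and $\Psi(M')$ is overholonomic. There is a natural morphism $\beta_g:\Psi(g^!M')\to g^!\Psi(M')$, compatible with composition. It is an isomorphism if $g$ is smooth.
\end{proposition}
\begin{proof}
(i) Locally, $\widehat\D^{(0)}$ is the $p$-adic completion of a noetherian ring, hence flat over that ring. By (D1), $\D^\dag$ is flat over $\D$. Coherent $\D$-modules are perfect complexes, so their duals commute with extension of scalars.

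(ii) The map from the algebraic transfer bimodule to the completed one gives $\Psi g_+M\to g_+\Psi M$. Work with right modules. Then $M$ has a left resolution by modules $\mathcal F\otimes_\O\D$, where $\mathcal F$ is a coherent $\O_P$-module with support proper over $P'$. Both pushforwards have finite cohomological amplitude, so we may assume $M=\mathcal F\otimes\D$. By the projection formula, applied at each level on the arithmetic side, our map is
$$(\mathbb Rg_*\mathcal F)^\wedge\otimes\D^\dag_{\P',\Q}\longrightarrow \mathbb Rg_*(\widehat{\mathcal F})\otimes\D^\dag_{\P',\Q}.$$
This is an isomorphism by the theorem on formal functions.

(iii) The map of transfer bimodules defines $\beta_g$, and it is compatible with composition. For smooth $g$ we may assume $M'=\D$. The relative Spencer complexes then show that $\beta_g$ is an isomorphism, by (D1).
\end{proof}

Now let $X$ be a closed subscheme of $P$. As usual, complexes on $X_K$ and on $X_s$ are complexes on the ambient space with support in them. By (ii), $\Psi$ sends the former to the latter, independently of $P$. A morphism $g:X\to X'$ extends to a morphism $G$ of suitable ambient schemes, and on the closed fiber $g^!=\RG_{X_s}G^!$. A morphism whose source is supported on $X_s$ factors uniquely through $\RG_{X_s}$. So $\beta_G$ induces $\beta_g:\Psi g^!\to g^!\Psi$.

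\begin{definition}
Suppose that $X_K$ is smooth of dimension $d$. We put
$$\omega_X=\O_{X_K}[d],\qquad \Psi_X=\Psi(\O_{X_K}),\qquad \K_X=\Psi(\omega_X)=\Psi_X[d].$$
Let $g:X\to X'$ be a morphism of such schemes, with $\K_{X'}$ overholonomic. Since $g^!\omega_{X'}=\omega_X$, the morphism $\beta_g$ gives $\tau_g:\K_X\to g^!\K_{X'}$.
\end{definition}

\begin{lemma}\label{tau}
The morphisms $\tau_g$ are compatible with composition, and $\tau_g$ is an isomorphism if $g$ is smooth. If $g$ is projective, the adjoint $g_+\K_X\to\K_{X'}$ of $\tau_g$ is the image under $\Psi$ of the trace map $\tr_g:g_+\omega_X\to\omega_{X'}$.
\end{lemma}
\begin{proof}
A smooth $g$ is locally the base change of a smooth $G$. So the first two assertions follow from Proposition \ref{formal} (iii). For the last one, embed $X$ in $\mathbb P^n\times P'$ and take for $G$ the projection. In both theories, the counit of $(G_+,G^!)$ is induced by the same map $R^nG_*\Omega^n\to\O$.
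\end{proof}
We denote this adjoint by $\tr_g$ as well.

\subsection{Cohomology of tubes}
Let $P$ be smooth and projective of relative dimension $c$, and let $S\subseteq P_s$ be closed. Let $\underline\Gamma^\dag_S$ be Berthelot's functor on $P_K^{\rm an}$ of sections vanishing on a strict neighborhood of the tube of $P_s-S$. We put $\Rg_c(]S[,-)=\Rg(P_K^{\rm an},\underline\Gamma^\dag_S-)$.

\begin{lemma}\label{tube}
If $\Psi(M)$ is overholonomic, there is a natural isomorphism
$$\Rg(P_s,\RG_S\Psi(M))\simeq\Rg_c(]S[,\Omega^\bullet\otimes M^{\rm an})[c].$$
\end{lemma}
\begin{proof}
Write $S$ as an intersection of divisors. Each side is then computed by the \v Cech complex of the localizations along the unions $T$ of these divisors. The de Rham complex of $\Psi(M)(^\dag T)=\D^\dag(^\dag T)\otimes_\D M$ is
$$\Omega^c(^\dag T)\otimes^{\mathbb L}_\D M\simeq\Omega^\bullet(^\dag T)\otimes_\O M[c].$$
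The module $M$ is a filtered colimit of coherent $\O$-modules. For the complement of a divisor, $j^\dag$ of a coherent sheaf is acyclic for specialization. So the last complex is $\mathbb R{\rm sp}_*\,j^\dag(\Omega^\bullet\otimes M^{\rm an})[c]$, compatibly with the \v Cech maps.
\end{proof}

\section{Hyodo--Kato isomorphism}\label{sec-hk}
In this section, $(Z,f)$ is a monomial pair of relative dimension $c$, and $j:U\to Z$ is the locus $f\neq0$. In coordinates we put $\theta_i=t_i\partial_i$.

\subsection{The module $B$}
Consider the logarithmic connection on $Z_K$
$$L_m=\O[x]/(x^m)\cdot f^x,\qquad \nabla f^x=x\,d\log f\cdot f^x,$$
and let $I_m$ be its restriction to $U_K$. The residues of $L_m$ are nilpotent, so $j_!I_m=\D\otimes_{\D(\log)}L_m$. The image of $j_!I_m\to j_+I_m$ is therefore $\D f^x$; note that $\theta_0f^x=xf^x$. We put
$$B=j_+I_m/\D f^x,\qquad F_aB=\ker x^{a+1},\qquad G^bB=x^bB .$$

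\begin{lemma}[{cf. \cite[\S5]{Liu}}]\label{B}
Let $m\geq c$.

(i) The module $B$ is killed by $x^c$ and is independent of $m$.

(ii) We have $Gr^F_aGr_G^bB\simeq\bigoplus_{\sharp J=a+b+1}\H^{\sharp J}_{Z_J}(\O)\cdot x^bf^x$.

(iii) If $Z=\A^{r+1}$ and $f=t_0\cdots t_r$, then $1\mapsto f^{x-1}$ induces $\D/\D(f,\theta_1-\theta_0,\dots,\theta_r-\theta_0)\simeq B$.
\end{lemma}
\begin{proof}
By smooth pullback we may compute on $\A^{r+1}$. The Weyl algebra is graded by $\mathbb Z^{r+1}$. Its part of degree $\nu$ is $w_\nu K[\theta_0,\dots,\theta_r]$, where $w_\nu=\prod_{\nu_i>0}t_i^{\nu_i}\prod_{\nu_i<0}\partial_i^{-\nu_i}$. Let $n(\nu)$ be the number of negative entries of $\nu$. Up to a unit of $K[x]/(x^m)$, we have $w_\nu f^x=x^{n(\nu)}t^\nu f^x$. Hence
$$B=\bigoplus_\nu K[x]/(x^{n(\nu)})\cdot t^\nu f^x .$$
This gives (i). It also shows that $Gr^F_aGr_G^bB$ has the basis $x^bt^\nu f^x$ with $n(\nu)=a+b+1$. So we get (ii), with the isomorphism that sends the class of a function $\gamma$ with poles along $\bigcup_{i\in J}Z_i$ to $\gamma x^bf^x$. This description does not depend on the coordinates.

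For (iii), note that $w_\mu f^{x-1}$ is a unit times $t^\mu f^{x-1}$, and that $s=\partial_0t_0$ acts on $f^{x-1}$ by $x$. So the map is surjective. The part of degree $\mu$ of the source is spanned by the $w_\mu s^l$, $l\geq0$. Let $J=\{i:\mu_i\leq0\}$. In the source, $w_\mu s^{\sharp J}$ is equal to $w_\mu\prod_{i\in J}\partial_it_i$, which lies in $\D f$. The same holds for the higher powers of $s$. So this part has dimension at most $\sharp J$, which is the dimension of its image.
\end{proof}

Let $I^\dag_m=\O(^\dag f)[x]/(x^m)\cdot f^x$, an overconvergent isocrystal along $f=0$. The algebraic module $\O[1/f]$ has the presentation of (D3), so $\Psi(\O[1/f])=\O(^\dag f)$. By d\'evissage and duality we obtain
$$\Psi(j_+I_m)=j_+I^\dag_m,\qquad\Psi(j_!I_m)=j_!I^\dag_m .$$
Thus $B^\dag:=\Psi(B)$ is the cokernel of $j_!I^\dag_m\to j_+I_m^\dag$. Up to a twist, it is the unipotent nearby cycle module of \cite{AC2}. In particular, it is overholonomic.

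The kernels of $j_!I_m\to j_+I_m$ form a pro-zero system. Indeed, $\DD I_m\simeq I_m$, and the projection $I_{m+c}\to I_m$ is dual to multiplication by $\pm x^c$, which is zero on $B$. So we have an isomorphism of pro-objects of the derived category
\begin{equation}\label{pro}
\{\RG_{f=0}\,j_!I^\dag_m[1]\}_m\simeq B^\dag .
\end{equation}

\subsection{Evaluation at $f=a$}
Fix a nonzero element $a$ of the maximal ideal of $\V$. Let $Z^a\subset Z$ be the subscheme $f=a$, and put $(f/a)^x=\exp(-x\log a)f^x$.

Let $X\subseteq Z^a$ be a closed subscheme with smooth generic fiber. Then $X_K\subset U_K$, and $(f/a)^x$ is a horizontal section of $I_m|_{X_K}$. This section defines a Gysin map
$$\gamma_X:\omega_X\longrightarrow j_!I_m[c]$$
on $Z_K$. Applying $\Psi$ and using (\ref{pro}), we obtain
\begin{equation}\label{rho}
\rho_X:\K_X\longrightarrow\{\RG_{X_s}j_!I^\dag_m[c]\}_m\simeq\RG_{X_s}B^\dag[c-1].
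\end{equation}
For $X=Z^a$, this is a morphism of modules $\rho:\Psi(\O[1/(f-a)]/\O)\to B^\dag$.

\begin{lemma}\label{formula}
Up to sign, $\rho$ sends $1/(f-a)$ to $(f/a)^x\sum_{n\geq0}a^nf^{-n-1}$.
\end{lemma}
\begin{proof}
Let $E\subset j_+I_m[1/(f-a)]$ be generated by $f^x$ and $(f/a)^x/(f-a)$. Up to sign, the composite of $\gamma_{Z^a}$ with $j_!I_m\to\D f^x$ is the class of the extension
$$0\to\D f^x\to E\to\O[1/(f-a)]/\O\to0 .$$
Since $|a|<1$, the function $f-a$ is invertible in $\O(^\dag f)$. This gives a map $\Psi(E)\to j_+I^\dag_m$. It induces a morphism from $\Psi$ of the above extension to
$$0\to\D^\dag f^x\to j_+I^\dag_m\to B^\dag\to0,$$
which is the identity on the left. The boundary map of the second extension defines (\ref{pro}). So the induced map on the right is $\pm\rho$.
\end{proof}

\begin{theorem}\label{hk}
The morphism $\rho:\Psi_{Z^a}\to B^\dag$ is an isomorphism.
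\end{theorem}
\begin{proof}
The assertion is local, and we use induction on the number $r+1$ of factors of $f$. By Lemma \ref{formula} and Proposition \ref{formal} (iii), we may assume $Z=\A^{r+1}$ and $f=t_0\cdots t_r$. Both modules are supported on $f=0$. If $r\geq1$ and $t_r$ is inverted, then $t_{r-1}t_r$ can be used as a coordinate in place of $t_{r-1}$. So, by induction and symmetry, $\rho$ is an isomorphism outside the origin. By (D2), its kernel and its cokernel are finite direct sums of copies of
$$\delta=\H^{\dag\, r+1}_{\{0\}}(\O)=\Bigl\{\sum_{\nu\in\mathbb N^{r+1}}c_\nu t^{-\nu}f^{-1}\ :\ |c_\nu|\leq C\eta^{|\nu|}\text{ for some }C>0,\ \eta<1\Bigr\}.$$

(i) For $b\in\{0,a\}$, put $M_b=\D/\D(f-b,\theta_1-\theta_0,\dots,\theta_r-\theta_0)$. Using $f,t_1,\dots,t_r$ as coordinates on $U$, we see that $M_a\simeq\O[1/(f-a)]/\O$. By Lemma \ref{B}, $M_0\simeq B$. We claim that
\begin{equation}\label{ext}
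{\rm Ext}^i_{\D^\dag}(\Psi(M_b),\delta)\simeq\textstyle\bigwedge^iK^r\qquad(b=0,a).
\end{equation}
The $r+1$ operators defining $M_b$ commute. Their symbols $f-b$ and $t_i\xi_i-t_0\xi_0$ cut out a subscheme of codimension $r+1$ in the cotangent bundle. Hence their Koszul complex is a free resolution of $M_b$. Since $\Psi$ is exact, the groups in (\ref{ext}) are the Koszul cohomology of these operators acting on $\delta$.

Write $\delta=\delta_0\oplus\delta_1\oplus\dots\oplus\delta_r$. Here $\delta_0$ consists of the series supported on $\nu_0=\dots=\nu_r$. For $i\geq1$, $\delta_i$ consists of those supported on the $\nu$ for which $i$ is the first index with $\nu_i\neq\nu_0$. The operators preserve this decomposition. On $\delta_i$ with $i\geq1$, the operator $\theta_i-\theta_0$ multiplies $c_\nu$ by the nonzero integer $\nu_0-\nu_i$. It is bijective there, because $|1/n|$ grows at most polynomially in $n$. So only $\delta_0$ contributes.

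On $\delta_0=\{\sum c_nf^{-n-1}\}$, the operators $\theta_i-\theta_0$ vanish, and $f-b$ sends $(c_n)$ to $(c_{n+1}-bc_n)$. Since $|b|<1$, this map is surjective, and its kernel is spanned by $(b^n)$. This proves (\ref{ext}).

(ii) By (\ref{ext}), the space $\Hom(B^\dag,\delta)$ is spanned by the map that sets $x=0$. Its composite with $\rho$ sends $1/(f-a)$ to $\pm\sum a^nf^{-n-1}$, which is not zero. Hence $\Hom({\rm coker}\,\rho,\delta)=0$, and $\rho$ is surjective.

(iii) We now have an exact sequence $0\to\delta^{\oplus l}\to\Psi(M_a)\to\Psi(M_0)\to0$. Apply $\mathbb R\Hom(-,\delta)$ and take Euler characteristics. We have $\mathbb R\Hom(\delta,\delta)=K$, and the other two terms contribute equally by (\ref{ext}). Hence $l=0$.
\end{proof}

\section{Nearby cycle of a strictly semi-stable scheme}\label{sec-ss}
\subsection{Frobenius and monodromy}
Let $X$ be projective and strictly semi-stable over $\V$, of relative dimension $d$. Let $(Z,f)$ be a monomial embedding of relative dimension $c$, with $f|_X=\pi$. We take $a=\pi$.

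\begin{proposition}\label{rhoX}
The morphism $\rho_X:\K_X\to\RG_{X_s}B^\dag[c-1]$ is an isomorphism. In particular, $\Psi_X$ is overholonomic.
\end{proposition}
\begin{proof}
Let $i:X\to Z^\pi$ be the immersion. Gysin maps are transitive. So, by Lemma \ref{tau}, $\rho_X$ is the composite of $\tau_i$ and of $\RG_{X_s}$ applied to the isomorphism of Theorem \ref{hk}. It remains to see that $\tau_i$ is an isomorphism.

Near a point of $X_s$, write $f=t_0\cdots t_r$ with all $t_i$ vanishing at that point. The $t_i$ define a smooth morphism $g$ from $Z^\pi$ to ${\rm Spec}\,\V[t_0,\dots,t_r]/(t_0\cdots t_r-\pi)$. By strict semi-stability, $gi$ is smooth too. By Lemma \ref{tau}, $\tau_g$ and $\tau_{gi}=i^!(\tau_g)\,\tau_i$ are isomorphisms. Hence so is $\tau_i$.
\end{proof}

We give $I^\dag_m$ its usual Frobenius structure \cite[\S2]{AC2}. For a local lift $F$ of Frobenius, it sends $x$ to $x/q$ and $F^*(f^x)$ to $(F^*f/f^q)^{x/q}f^x$. In terms of $z=f/\pi$, this reads
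\begin{equation}\label{phi}
\varphi(x)=x/q,\qquad\varphi(F^*(z^x))=\exp\Bigl(\frac xq\log\frac{F^*z}{z^q}\Bigr)\,z^x .
\end{equation}
Together with $N=-{\rm ord}(\pi)\,x$, it is a $(\varphi,N)$-structure. It induces one on $j_!I^\dag_m$ and on $B^\dag$. We transport it to $\Psi_X$ by $\rho_X$. We define $F_a$ and $G^b$ on $\Psi_X$ as on $B$. The monodromy filtration is $M_r=\sum_{a-b=r}F_a\cap G^b$.

\begin{corollary}\label{gr}
There is an isomorphism of $F$-modules
$$Gr^M_r\Psi_X\simeq\bigoplus_{\substack{a-b=r\\a,b\geq0}}\ \bigoplus_{\sharp J=a+b+1}\O_{D_J}(b).$$
In particular, $Gr^M_r\Psi_X$ is pure of weight $r-d$.
\end{corollary}
\begin{proof}
By Lemma \ref{B}, (D3) and (\ref{phi}), $Gr^F_aGr_G^bB^\dag$ is the direct sum of the $\O_{Z_{J,s}}(b)$ with $\sharp J=a+b+1$. The subscheme $D_J=Z_{J,s}\cap X_s$ is smooth of codimension $c-1-d$ in $Z_{J,s}$. So the functor $\RG_{X_s}[c-1-d]$ sends $\O_{Z_{J,s}}$ to $\O_{D_J}$. It is therefore exact on the filtrations of $B^\dag$, and we conclude by Proposition \ref{rhoX}. The weight of $\O_{D_J}(b)$ is $-(d-a-b)-2b=r-d$.
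\end{proof}

\subsection{Functoriality}
\begin{proposition}\label{funct}
The $(\varphi,N)$-structure on $\Psi_X$ is independent of the monomial embedding and of $\pi$. For $g:Y\to X_{\V'}$ as in Lemma \ref{lift}, the morphisms $\tau_g$ and $\tr_g$ are equivariant.
\end{proposition}
\begin{proof}
Suppose first that $g$ extends to $G:W\to Z_{\V'}$ with $G^*(f/\pi)=(h/\pi')^e$. Let $c'$ be the relative dimension of $W$. Let $I'_m$ be the module attached to $h$, with variable $y$. On the locus $h\neq0$, which is $G^{-1}(U)$, define
$$\kappa:I'_m\longrightarrow G^*I_m,\qquad y^l(h/\pi')^y\longmapsto(ex)^l\,G^*(f/\pi)^x .$$
This map is horizontal. Its overconvergent version $\kappa^\dag$ commutes with $\varphi$ by (\ref{phi}). It commutes with $N$ because $e\,{\rm ord}(\pi')={\rm ord}(\pi)$.

By adjunction, $\kappa$ gives $\kappa_!:j_!I'_m[c']\to G^!j_!I_m[c]$. The composite $\kappa_!\gamma_Y$ equals the composite of $\omega_Y\to G^!\omega_X$ with $G^!\gamma_X$. Indeed, both correspond to the section $G^*(f/\pi)^x$ on the generic fiber of $Y$. Apply $\Psi$ and compose with $\beta_G$. We get a commutative diagram of pro-objects
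\[\xymatrix{
\K_Y\ar[r]^{\tau_g}\ar[d]_{\rho_Y}^{\wr}&g^!\K_{X_{\V'}}\ar[d]^{g^!\rho_X}_{\wr}\\
\{\RG_{Y_s}j_!I'^\dag_m[c']\}_m\ar[r]&\{\RG_{Y_s}G^!j_!I^\dag_m[c]\}_m .
}\]
The bottom arrow is induced by $\beta_G\Psi(\kappa_!)$. This morphism has source $j_!I'^\dag_m[c']$, so it is determined by its localization along $h=0$, which is $\kappa^\dag$. Hence it is equivariant. So are $\tau_g$ and, by (D4), its adjoint $\tr_g$.

In general, apply this case to the two morphisms of Lemma \ref{lift}. The morphism $W'\to W$ shows that $W'$ and $W$ define the same structure on $\Psi_Y$, and $G$ gives the equivariance. The first assertion is the case $g={\rm id}_X$.
\end{proof}

\section{General coefficients and general models}\label{sec-gen}
We use de Jong's theorem \cite[6.5]{dJ} in the following form. Let $X$ be a flat projective $\V$-scheme with geometrically integral generic fiber. Then there are a finite extension $\V'/\V$, a projective strictly semi-stable $\V'$-scheme $Y$ with geometrically connected generic fiber, and an alteration $Y\to X_{\V'}$. We call $Y$ a semi-stable alteration of $X$.

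\subsection{Overholonomicity}
\begin{theorem}\label{main-coeff}
The functor $\Psi$ is exact and commutes with duality, proper pushforward and smooth pullback. If $M$ is of geometric origin, then $\Psi(M)$ is overholonomic of finite length, and each of its simple constituents admits a Frobenius structure for some power of Frobenius.
\end{theorem}
\begin{proof}
The first assertion is Proposition \ref{formal}. For the second, we have to show $\Psi(M)\in{\rm Hol}_F$. By (D4), we may enlarge $K$. Since $\Psi$ is exact and ${\rm Hol}_F$ is thick, we may assume that $M=\H^ig_+\O_{X_K}$, where $X_K$ is smooth and geometrically connected and $g$ is projective.

Embed $P$ as a closed subscheme of an open subscheme of $\mathbb P^n_\V$. Compactify $X_K$ over $\mathbb P^n_K$ by resolution of singularities. By Proposition \ref{formal} (ii), this reduces us to the case $P=\mathbb P^n_\V$. Take a flat projective model $X$ to which $g$ extends, and a semi-stable alteration $\alpha:Y\to X$, enlarging $K$ again.

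In characteristic zero, $\O_{X_K}$ is a direct summand of $\alpha_+\O_{Y_K}$. So $\Psi(M)$ is a direct summand of
$$\Psi(\H^i(g\alpha)_+\O_{Y_K})\simeq\H^i(g\alpha)_+\Psi_Y .$$
By section \ref{sec-ss} and (D4), this is an overholonomic module with a Frobenius structure.
\end{proof}

\subsection{Frobenius and monodromy on arbitrary models}
By a \emph{model} we mean a flat projective scheme over the valuation ring of a finite extension of $K$, whose generic fiber is smooth and geometrically connected. In this subsection we enlarge $K$ freely. Two $(\varphi,N)$-structures are identified if they agree over some finite extension.

\begin{lemma}\label{split}
Let $\alpha:Y\to X$ be a semi-stable alteration of a model $X$. There are finitely many projective strictly semi-stable schemes $Y_j$ over further extensions, and pairs of morphisms $p_j,p'_j:Y_j\to Y$ with $\alpha p_j=\alpha p'_j=:\alpha_j$, such that in
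$$\bigoplus_j\alpha_{j+}\K_{Y_j}\xrightarrow{\ \partial=(\tr_{p_j}-\tr_{p'_j})\ }\alpha_+\K_Y\xrightarrow{\ \tr_\alpha\ }\K_X$$
the morphism $\tr_\alpha$ is split surjective and is the cokernel of $\partial$. This remains true after applying any additive functor.
\end{lemma}
\begin{proof}
We work on the generic fibers, and let $d=\dim X_K$. For a morphism $g$ of smooth projective varieties of dimension $d$, let $g^*$ be the dual of $\tr_g$. Then $\tr_g\,g^*=\deg g$, where the degree is zero if $g$ is not dominant. So $\sigma=\alpha^*/\deg\alpha$ is a section of $\tr_\alpha$.

The endomorphisms of $\alpha_+\omega_Y$ form the Borel--Moore homology of $Y_K\times_{X_K}Y_K$ in degree $2d$. Under this identification, $\alpha^*\tr_\alpha$ is the class of the refined pullback of the diagonal of $X_K$; see \cite[\S2]{CH}. This identity can be checked over $\mathbb C$. The pullback is a $d$-cycle, and its first projection is $\deg(\alpha)[Y_K]$. Let $Y_j$ be semi-stable alterations of the closures of its geometric components in $Y\times_XY$, with projections $p_j,p'_j$. Then there are $c_j\in\Q$ such that
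$$\sigma\,\tr_\alpha=\sum_jc_j\,\tr_{p'_j}\,p_j^*,\qquad\sum_jc_j\deg p_j=1 .$$
Put $\varepsilon=(c_jp_j^*)_j$. We obtain
$$\tr_\alpha\,\partial=0,\qquad\tr_\alpha\,\sigma=1,\qquad\sigma\,\tr_\alpha+\partial\,\varepsilon=1 .$$
These identities imply the assertion. They are preserved by $\Psi$, by Lemma \ref{tau}, and by any additive functor.
\end{proof}

\begin{theorem}\label{main-model}
There is a unique way to give $\Psi_X$ a $(\varphi,N)$-structure over a finite extension of $K$, for all models $X$, such that:

(i) it is the structure of section \ref{sec-ss} when $X$ is strictly semi-stable;

(ii) for every morphism $g:X\to X'$ of models, $\tr_g:g_+\K_X\to\K_{X'}$ is equivariant.
\end{theorem}
\begin{proof}
Choose a semi-stable alteration $\alpha:Y\to X$. In Lemma \ref{split}, the morphism $\partial$ is equivariant by Proposition \ref{funct}. Hence $\varphi$, $\varphi^{-1}$ and $N$ descend uniquely to $\K_X$, and $\tr_\alpha$ becomes equivariant. This proves uniqueness and gives a structure for each choice of $Y$.

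Let $g:X\to X'$ be a morphism, and use $Y$ and $Y'$ to define the two structures. Choose a geometrically integral closed subvariety of $Y_K\times_{X'_K}Y'_K$ that is dominant and generically finite over $Y_K$. Let $Y''$ be a semi-stable alteration of its closure. By Proposition \ref{funct}, the trace maps of $Y''\to Y\to X$ and of $Y''\to Y'\to X'$ are equivariant. The first is split surjective, and the second is the composite of its pushforward with $\tr_g$. Hence $\tr_g$ is equivariant. The case $g={\rm id}_X$ shows that the structure is independent of $Y$, which gives (i).
\end{proof}

\section{Weight spectral sequence}\label{sec-wss}
\subsection{Construction}
Let $X$ be a model of relative dimension $d$. Enlarge $K$ so that the structure of Theorem \ref{main-model} is defined over it. By Proposition \ref{formal} (ii),
\begin{equation}\label{dR}
H^{n-d}(X_s,\Psi_X(-d))\simeq H^n_\dR(X_K).
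\end{equation}
So $H^n_\dR(X_K)$ acquires operators $\varphi$ and $N$.

\begin{theorem}\label{main-wss}
The $F$-module $\Psi_X$ is mixed. Its weight filtration gives a spectral sequence
$$E_1^{u,v}=H^{u+v-d}\bigl(X_s,\,Gr^W_{d-u}(\Psi_X(-d))\bigr)\Rightarrow H^{u+v}_\dR(X_K).$$
The term $E_1^{u,v}$ is pure of weight $v$, and the spectral sequence degenerates at $E_2$. If $X$ is strictly semi-stable, then $W$ is the monodromy filtration up to a shift, and
$$E_1^{u,v}\simeq\bigoplus_{i\geq\max(0,-u)}H^{v-2i}_{\rm rig}(D^{(u+2i)}/K)(-i).$$
\end{theorem}
\begin{proof}
For a semi-stable alteration $\alpha:Y\to X$, the $F$-module $\Psi_X$ is a quotient of $\H^0\alpha_+\Psi_Y$. So it is mixed, by Corollary \ref{gr} and (D5). The purity of $E_1^{u,v}$ follows from (D5). The differentials $d_r$ with $r\geq2$ connect terms of different weights, so they vanish. The last assertion follows from Corollary \ref{gr} with $(a,b)=(i,u+i)$ and from (\ref{rig}).
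\end{proof}

\subsection{Comparison with Hyodo--Kato cohomology}
The space $\bar K\otimes H^n_\dR(X_K)$ is identified with the extension of scalars of $D_{\rm pst}(H^n_{\text{\rm\'et}}(X_{\bar K},\Q_p))$. It therefore carries a linear power of Frobenius and a monodromy operator, which we call the classical ones. For semi-stable $X$ they are the operators of Hyodo--Kato \cite{Ts1}. We normalize the classical $N$ by ${\rm ord}(p)=1$, with the sign fixed in the proof below.

\begin{theorem}\label{comparison}
The operators $\varphi$ and $N$ given by {\rm(\ref{dR})} are the classical ones.
\end{theorem}
\begin{proof}
The classical operators are compatible with Poincar\'e duality. So it suffices to show that our operators on $H^{-n}(X_s,\K_X)=H^n_\dR(X_K)^\vee$ are dual to the classical ones. For a semi-stable alteration, the trace map on these groups is surjective and respects both structures. Hence we may assume that $X$ is strictly semi-stable.

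Take $(Z,f)$ as in Lemma \ref{embed}, with toric compactification $\bar Z$. Let $F$ be the $q$-th power map of $\bar Z$, and let $T$ be the tube of $X_s$.

(i) We recall the description of Ertl and Yamada \cite{EY}. The scheme $Z$ is defined over the Witt ring of $k$. With $F$, it is a global log smooth embedding, with a lift of Frobenius, of the log scheme $X_s$. So Hyodo--Kato cohomology tensored with $K$ is
$$\varinjlim_m H^n(T,\Omega^\bullet(\log)\otimes L_m^\vee).$$
The basis dual to the $x^lf^x$ consists of the divided powers of the Kim--Hain variable. The Frobenius is induced by $F$ and (\ref{phi}), and $N$ is ${\rm ord}(\pi)$ times the transpose of $x$. The Hyodo--Kato isomorphism $\iota$ onto $H^n_\dR(X_K)$ restricts a class to $X_K^{\rm an}$ and evaluates it on $(f/\pi)^x$.

(ii) The de Rham complex of $j_!I_m=\D\otimes_{\D(\log)}L_m$ is represented by $f\,\Omega^\bullet(\log)\otimes L_m$. Apply Lemma \ref{tube} to the extension by zero of $j_!I_m$ to $\bar Z_K$. Then (\ref{rho}) gives equivariant maps
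$$\rho_m:H^{-n}(X_s,\K_X)\longrightarrow H^{2c-n}_c(T,f\,\Omega^\bullet(\log)\otimes L_m),$$
induced by the Gysin map $\gamma_X$.

We claim that $\varphi$ acts on the target as $q^{-c}$ times the pullback of forms by $F$, combined with (\ref{phi}). First, the Frobenius of $j_!I^\dag_m$ extends that of $L_m$. Indeed, a $\D(\log)$-linear map $F^*L_m\to j_!I^\dag_m$ is the same as a map from $j_!F^*I^\dag_m$, so it is determined by its localization along $f=0$. Next, for an overholonomic $\E$, compare Berthelot's isomorphism $\Rg(\bar Z_s,\E)\simeq\Rg(\bar Z_s,F^*\E)$ with the pullback of forms. Both are induced by right $\D^\dag$-linear maps $\Omega^c\to\Omega^c\otimes_{\D^\dag}F^*\D^\dag$, and the first of these is an isomorphism. The endomorphisms of the right module $\Omega^c$ are scalars, so the two maps differ by a constant. By (\ref{rig}) for $\bar Z_s$, this constant is $q^{-c}$. This proves the claim.

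(iii) The exterior product, followed by $H^{2c}_c(T,\Omega^\bullet)\to H^{2c}_\dR(\bar Z_K)=K$, gives a pairing
$$H^n(T,\Omega^\bullet(\log)\otimes L_m^\vee)\times H^{2c-n}_c(T,f\,\Omega^\bullet(\log)\otimes L_m)\longrightarrow K .$$
Since $F$ has degree $q^c$, step (ii) gives $\langle\varphi\xi,\varphi\zeta\rangle=\langle\xi,\zeta\rangle$. By the definitions of $N$, we have $\langle N\xi,\zeta\rangle+\langle\xi,N\zeta\rangle=0$. The projection formula for the Gysin map gives
$$\langle\xi,\rho_m(w)\rangle=\pm\langle\iota(\xi),w\rangle,$$
with a sign that depends only on the degrees. Since $\iota$ is an isomorphism and $\rho_m$ is equivariant, the two structures are dual.
\end{proof}

\begin{corollary}
From $E_2$ on, the spectral sequence of Theorem \ref{main-wss} depends only on $X_K$. It is compatible with pullback, pushforward, cup product, Poincar\'e duality and algebraic correspondences of the generic fibers.
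\end{corollary}
\begin{proof}
By Theorem \ref{main-wss}, $E_2^{u,v}=E_\infty^{u,v}$ is the part of $H^{u+v}_\dR(X_K)$ on which $\varphi$ has weight $v$. By Theorem \ref{comparison}, $\varphi$ is the classical Frobenius, which commutes with these operations up to the usual Tate twists.
\end{proof}

\end{document}
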